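\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,microtype,indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}[1]{\begin{proof}[Proof of Claim~\ref{#1}]}{\end{proof}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\title{A Chv\'atal--Erd\H{o}s Theorem for Digraphs\\ of Bounded Independence Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Chv\'atal--Erd\H{o}s theorem, a graph on at least three vertices is Hamiltonian once its connectivity reaches its independence number. A question discussed by Jackson and Ordaz in 1990, and raised again by K\"uhn and Osthus, asks whether any function of the independence number has the same effect in digraphs. We show that a polynomial does: every $(100(k+1))^{90}$-strong digraph with independence number at most $k$ has a directed Hamiltonian cycle. More generally, every $(100(k+p))^{90}$-strong digraph with independence number at most $k$ can be partitioned into $p$ directed paths with arbitrarily prescribed ends. We also show that connectivity polynomial in $k$ and $\ell$ forces $\ell$ arc-disjoint Hamiltonian cycles. This extends a theorem of K\"uhn, Lapinskas, Osthus, and Patel from tournaments to all digraphs of bounded independence number.
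\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\kappa$ be a positive integer. A digraph $D$ is \emph{$\kappa$-strong} if it has more than $\kappa$ vertices and $D-S$ is strongly connected whenever $|S|<\kappa$. The \emph{independence number} $\alpha(D)$ is the largest size of a set of vertices that spans no arc. Chv\'atal and Erd\H{o}s~\cite{CE} proved in 1972 that every $k$-connected graph with at least three vertices and independence number at most $k$ is Hamiltonian. The following question asks for the weakest conceivable directed version of their theorem.

\begin{question}[Jackson and Ordaz~\cite{JO}; K\"uhn and Osthus~\cite{KO}]\label{q:main}
Is there a function $f_0$ such that every $f_0(k)$-strong digraph $D$ with $\alpha(D)\le k$ is Hamiltonian?
\end{question}

To the best of our knowledge, Question~\ref{q:main} has remained open. The case $k=1$ is Camion's theorem~\cite{Camion} on strong tournaments. For larger $k$, the classical results give spanning structures other than a single cycle. Gallai and Milgram~\cite{GM} proved that the vertices of $D$ can be partitioned into at most $\alpha(D)$ paths. Chen and Manalastas~\cite{CM} found a Hamiltonian path in every strong digraph with independence number two. Bessy and Thomass\'e~\cite{BT} showed that every strong digraph is covered by $\alpha(D)$ cycles, which may intersect.

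The closest earlier result that we know uses a larger parameter. Let $\alpha_2(D)$ be the largest size of a set of vertices that spans no cycle of length two. Jackson~\cite{Jackson} proved that every $2^k(k+2)!$-strong digraph with $\alpha_2(D)\le k$ is Hamiltonian, and Jackson and Ordaz~\cite{JO} conjectured that connectivity $k+1$ is enough. A bound on $\alpha_2$ provides a dense undirected graph inside $D$, whereas a bound on $\alpha$ need not provide a single cycle of length two. Indeed, $\alpha_2(D)=|V(D)|$ for every oriented graph $D$, so no bound in terms of $\alpha_2$ says anything about oriented graphs.

Much more is known for tournaments. A digraph is \emph{Hamilton $p$-linked} if, for any $2p$ distinct vertices $x_1,y_1,\ldots,x_p,y_p$, its vertex set can be partitioned into $p$ paths, the $s$-th of which runs from $x_s$ to $y_s$. It is \emph{$p$-linked} if such disjoint paths always exist but are not required to cover all vertices. Thomassen~\cite{Th84} showed that sufficiently strong tournaments are $p$-linked, and Pokrovskiy~\cite{Pok15} obtained a linear bound. K\"uhn, Lapinskas, Osthus, and Patel~\cite{KLOP} proved Thomassen's conjecture that sufficiently strong tournaments have $\ell$ arc-disjoint Hamiltonian cycles, and Pokrovskiy~\cite{Pok17} showed that connectivity $O(\ell^2)$ suffices. For general digraphs, no amount of connectivity forces even $2$-linkedness~\cite{Th91}.

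We answer Question~\ref{q:main} affirmatively, in the following stronger form.

\begin{theorem}\label{thm:main}
Let $k$ and $p$ be positive integers. Every $(100(k+p))^{90}$-strong digraph $D$ with $\alpha(D)\le k$ is Hamilton $p$-linked. In particular, every $(100(k+1))^{90}$-strong digraph $D$ with $\alpha(D)\le k$ is Hamiltonian.
\end{theorem}

The second statement follows from the first with $p=1$, by taking $y_1x_1$ to be an arc. Theorem~\ref{thm:main} assumes nothing about the order or the regularity of $D$, and it applies to oriented graphs. Since $\alpha(D)\le\alpha_2(D)$, it also contains Jackson's theorem with a polynomial bound, although it does not settle the exact conjecture of Jackson and Ordaz for $\alpha_2$. We have not optimized the exponent. The complete bipartite digraph with parts of sizes $k$ and $k-1$ shows that $f_0(k)\ge k$, and we do not know whether a linear function suffices.

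Our second result extends the theorem of K\"uhn, Lapinskas, Osthus, and Patel to every bounded independence number.

\begin{theorem}\label{thm:packing}
There is an absolute constant $C$ such that, for all positive integers $k$ and $\ell$, every $(2k\ell)^C$-strong digraph $D$ with $\alpha(D)\le k$ has $\ell$ pairwise arc-disjoint Hamiltonian cycles.
\end{theorem}

The proof of Theorem~\ref{thm:main} adapts the method by which Shan~\cite{Shan} proved Chv\'atal's toughness conjecture for dense almost regular graphs. That method joins boundedly many flexible clusters by an Euler circuit, and corrects imbalances along directed paths of an auxiliary digraph. We compare the two arguments at the start of Section~\ref{sec:proof}.

\medskip
\noindent\textbf{Organization.} Section~\ref{sec:prelim} contains the tools. In Section~\ref{sec:clusters} we construct the clusters, and in Section~\ref{sec:linkage} we prove Lemma~\ref{lem:linkage}, which finds disjoint paths joining them in a strongly connected pattern. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:packing} is deduced from it in Section~\ref{sec:packing}.

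\medskip
\noindent\textbf{Conventions and notation.} Digraphs are finite and have no loops or parallel arcs, but they may have cycles of length two. Auxiliary \emph{multidigraphs} may have loops and parallel arcs. We write $V(D)$ and $E(D)$ for the sets of vertices and arcs, $u\to v$ if $uv\in E(D)$, and $N^+(v)$ and $N^-(v)$ for the sets of out-neighbors and in-neighbors of $v$. We let $[q]=\{1,\ldots,q\}$.

Paths and cycles are directed, and a path may consist of one vertex. The \emph{ends} of a path are its initial and terminal vertices. A \emph{path system} is a family $\cP$ of pairwise vertex-disjoint paths, and $V(\cP)$ is the set of vertices it covers. A \emph{weight function} is a map $\mu\colon V(D)\to[0,\infty)$. The weight $\mu(S)$ of a set, path, or path system $S$ is the sum of the weights of its vertices.

In a $\kappa$-strong digraph, all in-degrees and out-degrees are at least $\kappa$. By Menger's theorem, if $B$ and $A$ are disjoint sets of at least $m$ vertices each and $m\le\kappa$, then there is a system of $m$ paths from $B$ to $A$ with no internal vertex in $A\cup B$.

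\section{Preliminaries}\label{sec:prelim}

We will find a bounded family of small clusters which every vertex can reach, and from which every vertex can be reached, in a few steps. Section~\ref{sec:clusters} obtains these clusters from the bound on the independence number alone. Section~\ref{sec:linkage} uses connectivity alone to join them to one another.

\subsection{Path covers, weights, and clusters}\label{sec:clusters}

We need the Gallai--Milgram theorem in a form that controls both ends of the paths. This form is known (see Bondy~\cite{Bondy}), and we include the short proof.

\begin{lemma}[Gallai and Milgram~\cite{GM}]\label{lem:GM}
Let $\alpha(D)\le k$, and let $\cP$ be a path system in $D$ with $|\cP|>k$. Then there is a path system $\cP'$ with $V(\cP')=V(\cP)$ and $|\cP'|=|\cP|-1$, all of whose initial vertices are initial vertices of $\cP$, and all of whose terminal vertices are terminal vertices of $\cP$.
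\end{lemma}

\begin{proof}
We use induction on $|V(\cP)|$. The set $T$ of terminal vertices has more than $k$ elements, so $u\to v$ for some $u,v\in T$. If $v$ forms a path of $\cP$ by itself, append $v$ to the path ending in $u$. Otherwise, let $w$ be the predecessor of $v$ on its path. Delete $v$ and apply induction. The terminal vertices of the resulting system are all but one of the vertices of $(T\setminus\{v\})\cup\{w\}$. If $w$ is among them, append $v$ to the path ending in $w$. If not, then $u$ is among them, and we append $v$ to the path ending in $u$.
\end{proof}

Motzkin and Straus~\cite{MS} proved that if a graph $G$ has no clique on more than $k$ vertices, then $\sum_{uv\in E(G)}\mu(u)\mu(v)\le\frac12(1-\frac1k)\mu(V(G))^2$ for every weight function $\mu$. This has the following consequence.

\begin{lemma}\label{lem:MS}
Let $\alpha(D)\le k$, let $\mu$ be a weight function, and let $W\subseteq V(D)$. If $\mu(w)\le\mu(W)/(3k)$ for all $w\in W$, then
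\[
\sum_{uv\in E(D[W])}\mu(u)\mu(v)\ge\frac{\mu(W)^2}{3k}.
\]
In particular, if $|W|\ge3k$, then some vertex of $W$ has at least $|W|/(3k)$ out-neighbors in $W$, and some vertex of $W$ has at least $|W|/(3k)$ in-neighbors in $W$.
\end{lemma}

\begin{proof}
The sum of $\mu(u)\mu(v)$ over all unordered pairs of distinct vertices of $W$ is at least $\frac12(1-\frac1{3k})\mu(W)^2$. By the Motzkin--Straus theorem, the nonadjacent pairs contribute at most $\frac12(1-\frac1k)\mu(W)^2$. Subtracting gives the inequality. For the last statement, give every vertex weight one.
\end{proof}

Let $L$ be a positive integer. An \emph{$L$-cluster} consists of a path $u_0y_1u_1y_2\cdots y_mu_m$ and two disjoint subsets $A$ and $B$ of $Y=\{y_1,\ldots,y_m\}$, each of size $L$, such that
\begin{enumerate}[label=(C\arabic*)]
\item $u_{i-1}\to u_i$ for every $i\in[m]$;
\item for all $a\in A$ and $b\in B$, at least $L$ vertices $y\in Y\setminus(A\cup B)$ satisfy $a\to y\to b$.
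\end{enumerate}
We call the path $u_0u_1\cdots u_m$ the \emph{spine} and $Y$ the \emph{reservoir} of the cluster. By (C2), paths entering $A$ can be joined to paths leaving $B$ in any pairing, provided there are at most $L$ of them. By (C1), the reservoir vertices that are left over can be inserted into the spine. Thus the spine is an absorbing path in the sense of~\cite{RRS}. We obtain (C2) by a simple instance of dependent random choice~\cite{FS}.

\begin{lemma}\label{lem:cluster}
Let $\alpha(D)\le k$, and let $t\ge100k$ and $L\ge1$ be integers. Every set $U$ of at least $(tL)^6$ vertices contains an $L$-cluster with at most $(tL)^3$ vertices.
\end{lemma}

\begin{proof}
Deleting one arc from each cycle of length two does not change $\alpha(D)$, so we may assume that there is no such cycle. Let $m=t^2L^3$. Call an arc $uv$ of $D[U]$ \emph{thick} if at least $2m$ vertices $y\in U$ satisfy $u\to y\to v$.

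By Lemma~\ref{lem:MS}, any set of $18k^2m$ vertices of $U$ contains a vertex $u$ with at least $6km$ out-neighbors in the set. One of these out-neighbors, say $v$, has at least $2m$ in-neighbors among them, so $uv$ is thick. Hence the thick arcs form a digraph on $U$ with independence number less than $18k^2m$, and Lemma~\ref{lem:GM} partitions $U$ into fewer than $18k^2m$ paths of thick arcs. Since $|U|\ge t^2m^2\ge18k^2m(m+1)$, there is a path $u_0u_1\cdots u_m$ of thick arcs. We can now greedily choose distinct vertices $y_1,\ldots,y_m\in U$ outside this path with $u_{i-1}\to y_i\to u_i$. This gives (C1), and $2m+1\le(tL)^3$.

From now on we work in $D[Y]$, where $Y=\{y_1,\ldots,y_m\}$. By Lemma~\ref{lem:MS}, fewer than $m/4$ vertices have out-degree less than $m/(12k)$, and the same holds for in-degrees. So at least $m/2$ vertices have both degrees at least $m/(12k)$. Call an ordered pair $(a,b)$ \emph{bad} if fewer than $3L$ vertices $y$ satisfy $a\to y\to b$. There are at most $3Lm^2$ triples $(a,y,b)$ with $a\to y\to b$ and $(a,b)$ bad. Therefore some vertex $y$ with both degrees at least $m/(12k)\ge L$ has at most $6Lm$ bad pairs in $N^-(y)\times N^+(y)$.

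Choose sets $A\subseteq N^-(y)$ and $B\subseteq N^+(y)$ of size $L$ independently and uniformly at random. They are disjoint, and the expected number of bad pairs in $A\times B$ is at most
\[
L^2\cdot\frac{6Lm}{(m/(12k))^2}=\frac{864k^2L^3}{m}<1.
\]
A choice with no bad pair satisfies (C2), because $|A\cup B|=2L$.
\end{proof}

In general, no bounded set of vertices dominates a digraph of bounded independence number. However, Harutyunyan, Le, Newman, and Thomass\'e~\cite{HLNT} showed that the \emph{fractional} domination number is at most $2\alpha(D)$. Part (i) of the next lemma is a variant of their result in which all weights are small. Part (ii) says that boundedly many clusters dominate most of the weight.

\begin{lemma}\label{lem:structure}
Let $t\ge100k$ and $L\ge1$ be integers, let $M=t^3(tL)^6$, and let $D$ be a digraph with $\alpha(D)\le k$ and at least $M$ vertices. Then there are a weight function $\mu$ with $\mu(V(D))=1$ and $\mu(v)\le1/M$ for all $v$, sets $X,Z\subseteq V(D)$, and $q$ vertex-disjoint $L$-clusters with distinguished sets $A_i,B_i$, $i\in[q]$, such that
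\begin{enumerate}[label=(\roman*)]
\item $|X|<2M$, and $\mu(N^+(v))\ge16/t$ and $\mu(N^-(v))\ge16/t$ for every $v\notin X$;
\item $\mu(V(D)\setminus Z)\le2/t$, and every vertex of $Z$ has at least $L/t$ out-neighbors in some $A_j$ and at least $L/t$ in-neighbors in some $B_i$;
\item $2\le q\le t^2$, and each cluster has at most $(tL)^3$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of weight functions of total weight one with all values at most $1/M$. It is nonempty, compact, and convex. Define the bilinear form
\[
\varphi(\nu,\mu)=\sum_{uv\in E(D)}\nu(u)\mu(v)=\sum_u\nu(u)\mu(N^+(u)).
\]
Lemma~\ref{lem:MS} gives $\varphi(\nu,\nu)\ge1/(3k)$ for every $\nu\in\Delta$. By the minimax theorem, some $\mu^+\in\Delta$ satisfies $\varphi(\nu,\mu^+)\ge1/(3k)$ for all $\nu\in\Delta$. Taking $\nu$ uniform on a set of $M$ vertices shows that fewer than $M$ vertices $v$ have $\mu^+(N^+(v))<1/(3k)$. Symmetrically, there is $\mu^-\in\Delta$ such that fewer than $M$ vertices $v$ have $\mu^-(N^-(v))<1/(3k)$. Let $X$ consist of the exceptional vertices of both kinds, and let $\mu=(\mu^++\mu^-)/2$. Since $1/(6k)\ge16/t$, (i) holds.

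We choose the clusters greedily in two rounds. During the first round, let $W$ be the set of vertices that have fewer than $L/t$ out-neighbors in each set $A_j$ chosen so far. Initially $W=V(D)$. Suppose that $\mu(W)>1/t$, and let
\[
U=\{u\in W:\mu(N^-(u)\cap W)\ge\mu(W)/(6k)\}.
\]
By Lemma~\ref{lem:MS},
\[
\frac{\mu(W)^2}{3k}\le\sum_{u\in W}\mu(u)\mu(N^-(u)\cap W)\le\mu(U)\mu(W)+\frac{\mu(W)^2}{6k}.
\]
Hence $\mu(U)\ge\mu(W)/(6k)\ge1/t^2$, and $|U|\ge M/t^2=t(tL)^6$. As long as at most $t^2$ clusters have been chosen, at least $(tL)^6$ vertices of $U$ lie outside them. Lemma~\ref{lem:cluster} gives a new cluster among these vertices, with distinguished sets $A$ and $B$, say.

Let $W'$ be the set of vertices of $W$ with at least $L/t$ out-neighbors in $A$. Since $A\subseteq U$,
\[
\frac{16L}{t}\mu(W)\le\sum_{w\in W}\mu(w)\,|N^+(w)\cap A|\le L\mu(W')+\frac Lt\mu(W).
\]
So $\mu(W')\ge15\mu(W)/t>15/t^2$. Each step removes $W'$ from $W$, and therefore $\mu(W)\le1/t$ after at least one and at most $t^2/15$ steps.

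In the second round we start again from $W=V(D)$ and add further disjoint clusters in the same way. This time we interchange in-neighbors and out-neighbors and use $B$ in place of $A$. Let $Z$ consist of the vertices that lie in neither of the two final sets $W$. Then (ii) and (iii) hold.
\end{proof}

\subsection{Linkage between clusters}\label{sec:linkage}

We start with a rerouting lemma. It is a form of the argument behind Pym's linkage theorem~\cite{Pym}; see also~\cite{CHR}.

\begin{lemma}\label{lem:reroute}
Let $\cP$ and $\cQ$ be path systems in a digraph. Then there are paths $P'$, one for each $P\in\cP$, and a subfamily $\cQ'\subseteq\cQ$ with $|\cQ'|\ge|\cQ|-|\cP|$, which together form a path system and have the following property. Each $P'$ either equals $P$, or follows some $Q\in\cQ$ from its initial vertex to a vertex of $P$ and then follows $P$ to its terminal vertex.
\end{lemma}

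\begin{proof}
Choose a nonempty initial segment $Q^*$ of each $Q\in\cQ$, and let $W$ be the set of vertices on these segments. For each $P\in\cP$ that meets $W$, let $v_P$ be the last vertex of $P$ in $W$. Call the choice \emph{admissible} if every segment $Q^*\ne Q$ ends in one of the vertices $v_P$. Taking $Q^*=Q$ for all $Q$ is admissible. Fix an admissible choice with $W$ minimal.

Suppose that some $v_P$ lies on $Q^*$ but is not its terminal vertex, and shorten $Q^*$ so that it ends in $v_P$. The vertex $v_P$ and the terminal vertices of the other segments stay in $W$. Any of them that was the last vertex in $W$ on a path of $\cP$ still has this property. The new choice is therefore admissible, contrary to minimality.

Thus each $v_P$ is the terminal vertex of a segment, and distinct paths $P$ give distinct segments. Let $P'$ be this segment followed by the part of $P$ after $v_P$, and let $P'=P$ if $P$ avoids $W$. Let $\cQ'$ consist of the paths $Q$ for which $Q^*$ contains no $v_P$. By admissibility, $Q^*=Q$ for these paths. The part of $P$ after $v_P$ avoids $W$, so all the resulting paths are disjoint.
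\end{proof}

The next lemma is our directed substitute for~\cite[Lemma~2.6]{Shan}, which joins the parts of a partition of a tough graph by a matching that forms edge-disjoint spanning trees on the parts. In a digraph we need paths in place of single edges, and by~\cite{Th91} we cannot prescribe their ends. We therefore let a path heading for the $j$-th cluster stop anywhere in a set $V_j$. The sets $V_j$ cover everything outside the clusters, and this freedom makes the statement true in all sufficiently strong digraphs. The proof contracts cycles as in Edmonds' branching algorithm~\cite{Edmonds}.

\begin{lemma}\label{lem:linkage}
Let $q\ge2$, $r\ge1$, $m\ge4q^2r$, and $L\ge4qm$ be integers. Let $D$ be a $3qL$-strong digraph whose vertex set is the disjoint union of sets $A_i,B_i,V_i$, $i\in[q]$, where $|A_i|=|B_i|=L$ and $V_i$ may be empty. Let $\mu$ be a weight function with $\mu(V(D))\le1$. Then there are a strongly connected multidigraph $F$ on $[q]$ with at most $2q-2$ arcs, and a system $\cL_e$ of $r$ paths for each $e\in E(F)$, such that
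\begin{enumerate}[label=(\roman*)]
\item if $e$ goes from $i$ to $j$, then each path of $\cL_e$ starts in $B_i$, ends in $A_j\cup V_j$, and has all its internal vertices in $V_1\cup\cdots\cup V_q$;
\item all these paths are pairwise disjoint, and their total weight is at most $4q^2r/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $I\subseteq[q]$, let $B_I=\bigcup_{i\in I}B_i$ and $V_I=\bigcup_{i\in I}V_i$. For $j\notin I$, an \emph{$(I,j)$-path} is a path that starts in $B_I$, ends in $A_j\cup V_j$, and has all its internal vertices in $V_I$.

\medskip
\noindent\textbf{Choosing the pattern.}
We construct proper subsets $I_1,\ldots,I_h$ of $[q]$, indices $j_a\notin I_a$, and systems $\cQ_a$ of $m$ paths such that
\begin{equation}\label{eq:Qa}
\begin{minipage}{0.88\textwidth}
each path of $\cQ_a$ is an $(I_a,j_a)$-path of weight at most $1/m$ that contains no terminal vertex of a path of $\cQ_1\cup\cdots\cup\cQ_{a-1}$.
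\end{minipage}
\end{equation}
Paths from different systems may intersect for now.

We maintain a partition of $[q]$, starting with the partition into singletons. If some class is not yet on the list $I_1,I_2,\ldots$, we append it as $I_a$ and choose $j_a$ and $\cQ_a$ as described below. When all classes are listed, each class $I_a$ points to the different class containing $j_a$. These pointers contain a directed cycle, and we merge the classes on one such cycle. We stop when $[q]$ is the only class. There are at most $q-1$ merges, so $h\le2q-2$. For $a<b$, either $I_a\subseteq I_b$ or $I_a\cap I_b=\emptyset$.

To choose $j_a$ and $\cQ_a$, fix $i\in I_a$ and $j\notin I_a$. Delete all the sets $A_1,B_1,\ldots,A_q,B_q$ except $B_i$ and $A_j$, and delete the at most $2qm$ terminal vertices of the earlier systems. What remains is $(q+1)m$-strong, contains $B_i$, and contains at least $L-2qm\ge(q+1)m$ vertices of $A_j$. Menger's theorem gives $(q+1)m$ disjoint paths from $B_i$ to $A_j$ with no internal vertex in these sets. Stop each path at its first vertex outside $B_i\cup V_{I_a}$. It then becomes an $(I_a,j')$-path for some $j'\notin I_a$. At most $m$ of the paths have weight greater than $1/m$, and $m$ of the others have the same index $j'$. We take these paths as $\cQ_a$ and this index as $j_a$.

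\medskip
\noindent\textbf{Making the paths disjoint.}
For $a=h,h-1,\ldots,0$, we construct a path system $\cP_a$ such that
\begin{enumerate}[label=(\alph*)]
\item $\cP_a$ consists of $qr$ paths for each $b$ with $a<b\le h$, and the paths belonging to $b$ are $(I_b,j_b)$-paths;
\item $V(\cP_a)\subseteq V(\cQ_{a+1})\cup\cdots\cup V(\cQ_h)$, and each path of $\cP_a$ has weight at most $(h-a)/m$.
\end{enumerate}
Let $\cP_h=\emptyset$, and suppose that $\cP_a$ is given for some $a\ge1$. Discard the paths of $\cQ_a$ that contain a terminal vertex of $\cP_a$, and apply Lemma~\ref{lem:reroute} to $\cP_a$ and the remaining paths of $\cQ_a$. The resulting subfamily $\cQ'$ has at least $m-2|\cP_a|\ge m-2(h-1)qr\ge qr$ paths. Let $\cP_{a-1}$ consist of the paths $P'$ for $P\in\cP_a$, together with $qr$ paths of $\cQ'$. Property (b) follows from~\eqref{eq:Qa}.

To verify (a), suppose that a path $P$ belonging to $b>a$ is rerouted along $Q\in\cQ_a$, and let $v$ be the vertex at which $P'$ passes from $Q$ to $P$. The vertex $v$ is not the terminal vertex of $P$, since $Q$ was not discarded. It is not the terminal vertex of $Q$, by (b) and~\eqref{eq:Qa}. Hence
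\[
v\in(B_{I_a}\cup V_{I_a})\cap(B_{I_b}\cup V_{I_b}).
\]
So $I_a$ meets $I_b$, and thus $I_a\subseteq I_b$. It follows that $P'$ starts in $B_{I_b}$ and has all its internal vertices in $V_{I_b}$. Its terminal vertex is that of $P$, so $P'$ is again an $(I_b,j_b)$-path.

\medskip
\noindent\textbf{The multidigraph $F$.}
For each $a\in[h]$, some $r$ of the $qr$ paths of $\cP_0$ belonging to $a$ start in the same set $B_{i_a}$, where $i_a\in I_a$. Give $F$ an arc $e$ from $i_a$ to $j_a$, and let $\cL_e$ consist of these $r$ paths. Then (i) holds, and (ii) holds because the total weight is at most $hr\cdot h/m\le4q^2r/m$.

Finally, every class that ever appears in the partition induces a strongly connected subgraph of $F$. This is clear for singletons. When classes are merged along a cycle of pointers, the arcs $i_aj_a$ lead from each of these classes to the next, so the property passes to their union. In particular, it holds for $[q]$.
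\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The plan comes from Shan~\cite{Shan}, who in turn builds on K\"uhn, Lo, Osthus, and Staden~\cite{KLOS}. One finds boundedly many clusters in which ends can be paired freely, joins them by an Euler circuit, and repairs each imbalance along a directed path in a strongly connected auxiliary digraph. Related partitions and balancing arguments were used for dense regular digraphs by Lo, Patel, and Y{\i}ld{\i}z~\cite{LPY}.

Our digraphs are far from regular and may have bounded minimum out-degree, and this forces two changes. First, the clusters do not cover the digraph. We cover the other vertices by few paths and attach these to the clusters through dominating sets, as was done for tournaments in~\cite{KLOP}, but with fractional domination. Second, the connections between clusters are long paths, so an unwanted connection cannot simply be dropped without uncovering its vertices. Lemma~\ref{lem:GM} removes this difficulty: a system of parallel connections can be replaced by any smaller number of them, down to $k$, on the same vertex set.

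\begin{proof}
Let
\[
t=100(k+p),\qquad r=t^3,\qquad L=t^{13},\qquad M=t^3(tL)^6=t^{87}.
\]
Let $D$ be a $t^{90}$-strong digraph with $\alpha(D)\le k$, and let $T=\{x_1,y_1,\ldots,x_p,y_p\}$ be a set of $2p$ vertices. To \emph{extend} a path at its terminal vertex is to append an out-neighbor of that vertex, and to extend it at its initial vertex is to prepend an in-neighbor.

\medskip
\noindent\textbf{The clusters.}
Apply Lemma~\ref{lem:structure} to $D-T$ to obtain $\mu$, $X$, $Z$, and $q\le t^2$ clusters. Give the vertices of $T$ weight zero. Let $Y_i\supseteq A_i\cup B_i$ be the reservoir of the $i$-th cluster, let $Y=\bigcup_iY_i$, and let $K$ be the set of all vertices in the clusters. Then $|K|\le t^2(tL)^3=t^{44}$, so $\mu(K)\le1/t$. We call a vertex \emph{typical} if it lies outside $T\cup X$.

\medskip
\noindent\textbf{The exceptional vertices.}
Regard each vertex of $T$ and of $X\setminus(K\cup Z)$ as a one-vertex path. We extend each spine and each vertex of $X\setminus(K\cup Z)$ at both ends, each $x_s$ at its terminal end only, and each $y_s$ at its initial end only. This requires at most $2q+2|X|+2p\le5M$ new vertices. We choose them to be distinct typical vertices outside $K$, each of weight at most $1/(5Mt)$. At each choice, the number of forbidden vertices is at most
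\[
|T|+|X|+|K|+5M+5Mt<t^{90},
\]
so a suitable neighbor exists. The set $H$ of new vertices has $\mu(H)\le1/t$.

Let $\cX$ be the system of three-vertex paths obtained from $X\setminus(K\cup Z)$, and let $\cS$ be the system of $q+2p$ paths obtained from the spines and from $T$. Call an end of a path \emph{loose} if it is not in $T$. All loose ends of $\cS$ and $\cX$ are typical. Let
\[
R=V(D)\setminus\bigl(V(\cS)\cup V(\cX)\cup Y\bigr)\qquad\text{and}\qquad Z'=Z\setminus(K\cup H).
\]
Then $Z'\subseteq R$, and every vertex of $R\setminus Z'$ is typical. Since $\mu(V(D)\setminus Z')\le4/t$, Lemma~\ref{lem:structure}(i) gives
\begin{equation}\label{eq:typical}
\mu(N^+(v)\cap Z')\ge\frac{12}t\quad\text{and}\quad\mu(N^-(v)\cap Z')\ge\frac{12}t\qquad\text{for every typical }v.
\end{equation}

\medskip
\noindent\textbf{The links.}
We now join the clusters to one another.

\begin{claim}\label{cl:links}
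There are a strongly connected multidigraph $F$ on $[q]$ with at most $2q-2$ arcs and, for each arc $e$ from $i$ to $j$, a system $\cL_e$ of $r$ paths from $B_i$ to $A_j$ with all internal vertices in $R$. All these paths are pairwise disjoint, and their total weight is at most $2/t^3$.
\end{claim}

\begin{claimproof}{cl:links}
By Lemma~\ref{lem:structure}(ii), we can split $Z'$ into disjoint sets $Z_1,\ldots,Z_q$ so that every vertex of $Z_j$ has at least $L/t$ out-neighbors in $A_j$. By~\eqref{eq:typical} and $q\le t^2$, we can then split $R$ into disjoint sets $V_1,\ldots,V_q$ with $Z_j\subseteq V_j$ and
\begin{equation}\label{eq:cell}
\mu(N^+(v)\cap Z_j)\ge12/t^3\qquad\text{for every }v\in V_j\setminus Z_j.
\end{equation}
The subdigraph induced by $R\cup\bigcup_i(A_i\cup B_i)$ omits only vertices of $T\cup K\cup H\cup X$, and there are at most $8M$ of these. It is therefore $3qL$-strong. Apply Lemma~\ref{lem:linkage} to it with $m=4t^{10}$, noting that $m\ge4q^2r$ and $L\ge4qm$. We obtain $F$ and at most $2qr\le2t^5$ disjoint paths of total weight at most $1/t^3$.

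It remains to extend the paths that end in some $V_j$, and we treat them one at a time. If a path ends in $V_j\setminus Z_j$, we first append an unused vertex of $Z_j$. Once it ends in $Z_j$, we append an unused vertex of $A_j$. At most $4t^5$ vertices are added altogether, so the weight in use never exceeds $1/t^3+4t^5/M\le2/t^3$. Hence~\eqref{eq:cell} always provides the required vertex of $Z_j$. The required vertex of $A_j$ exists because at most $2t^5<L/t$ vertices of $A_j$ are ever used.
\end{claimproof}

We call the paths of Claim~\ref{cl:links} \emph{links}.

\medskip
\noindent\textbf{Covering the other vertices.}
We next cover everything outside the links and the reservoirs by boundedly many paths attached to the clusters.

\begin{claim}\label{cl:cover}
The links are contained in a path system whose other members are
\begin{enumerate}[label=(\alph*)]
\item at most $k+q$ paths, called \emph{free}, each going from some $B_i$ to some $A_j$, such that every spine is a subpath of a free path;
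\item for each $s\in[p]$, a path $S_s$ from $x_s$ to some $A_{a(s)}$ and a path $S'_s$ from some $B_{b(s)}$ to $y_s$.
\end{enumerate}
This system covers $V(D)\setminus Y$ and avoids every set $Y_i\setminus(A_i\cup B_i)$.
\end{claim}

\begin{claimproof}{cl:cover}
Let $Z''$ be the set of vertices of $Z'$ that lie on no link. By~\eqref{eq:typical} and Claim~\ref{cl:links}, each typical vertex has at least $11M/t$ out-neighbors and at least $11M/t$ in-neighbors in $Z''$.

Take the paths of $\cX$, and add as one-vertex paths the vertices of $R\setminus Z'$ that lie on no link. All ends of these paths are typical. Repeated use of Lemma~\ref{lem:GM} gives a system $\cP$ of at most $k$ paths on the same vertex set, still with typical ends. Extend the paths of $\cP\cup\cS$ at all their loose ends by distinct vertices of $Z''$. This is possible since only $2(k+q+p)<11M/t$ vertices are needed, at most.

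Now add the unused vertices of $Z''$ to $\cP$ as one-vertex paths. All ends of $\cP$ lie in $Z''$, so Lemma~\ref{lem:GM} again reduces $\cP$ to at most $k$ paths with all ends in $Z''$. The paths of $\cS$ take no part in either reduction. At this point the links, $\cP$, and $\cS$ together cover $V(D)\setminus Y$.

Finally, extend each path of $\cP\cup\cS$ by an unused vertex of some $A_j$ at its terminal vertex, if that end is loose, and by an unused vertex of some $B_i$ at its initial vertex, if that end is loose. Lemma~\ref{lem:structure}(ii) offers at least $L/t$ candidates each time, while at most $4t^5+2(k+q+p)<L/t$ vertices of $Y$ are ever used. The paths that arise from $\cP$ and from the spines are the free paths. Those that arise from $T$ are the paths in (b).
\end{claimproof}

\medskip
\noindent\textbf{Balancing.}
Say that a link or free path from $B_i$ to $A_j$ has \emph{type} $(i,j)$. Since $F$ is strongly connected, we can choose the following paths and cycles in $F$, where paths without arcs are allowed:
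\begin{enumerate}[label=(\arabic*)]
\item for each $e\in E(F)$, $k$ copies of a cycle through $e$;
\item for each free path of type $(i,j)$, a path from $j$ to $i$;
\item for each $s\in[p]$, a path $\Pi_s$ from $a(s)$ to $b(s)$.
\end{enumerate}
Let $\lambda_e$ be the number of chosen paths and cycles that contain the arc $e$. Then
\[
k\le\lambda_e\le k(2q-2)+(k+q)+p\le r.
\]
Apply Lemma~\ref{lem:GM} to $\cL_e$ exactly $r-\lambda_e$ times. This replaces $\cL_e$ by a system of $\lambda_e$ paths of the same type on the same vertex set, and we continue to call these paths links. Assign the links of $\cL_e$ bijectively to the occurrences of $e$ in (1), (2), and (3).

\medskip
\noindent\textbf{The Euler circuit.}
Form a multidigraph on $[q]$ with one arc from $i$ to $j$ for each free path of type $(i,j)$, and one for each link of type $(i,j)$ assigned in (1) or (2). It is an arc-disjoint union of closed trails, and by (1) it contains a copy of $F$. Hence it has an Euler circuit that starts and ends at $a(1)$.

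We arrange all our paths of $D$ into $p$ sequences. The first consists of $S_1$, then the free paths and links in the order of the Euler circuit, then the links assigned to $\Pi_1$, and then $S'_1$. For $s\ge2$, the $s$-th sequence consists of $S_s$, the links assigned to $\Pi_s$, and $S'_s$. Every path occurs exactly once.

Whenever one path follows another in a sequence, the first ends in $A_j$ and the second starts in $B_j$ for the same index $j$. There are at most $2qr+k+q+2p<L$ such junctions. By (C2), we can bridge each of them through its own vertex of $Y_j\setminus(A_j\cup B_j)$. The sequences thus become disjoint paths from $x_s$ to $y_s$, $s\in[p]$, that cover $V(D)\setminus Y$.

Each spine is still a subpath of the first of these paths. Every uncovered vertex lies in a reservoir, so we can insert it between the two consecutive spine vertices to which it is attached. Different reservoir vertices use different arcs of the spines. The resulting $p$ paths partition $V(D)$, and so $D$ is Hamilton $p$-linked.
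\end{proof}

\section{Proof of Theorem~\ref{thm:packing}}\label{sec:packing}

Deleting a few Hamiltonian cycles increases the independence number by only a bounded factor, but it could destroy the connectivity. We prevent this by reserving one path system for each cycle in advance.

\begin{proof}
Let
\[
k'=(2\ell+1)k,\qquad\kappa'=(100(k'+1))^{90},\qquad d=\kappa'+4\ell,
\]
\[
t=100k,\qquad L=td,\qquad M=t^3(tL)^6,\qquad p=\ell d(2t^2L)^2,
\]
and let $\kappa=3M+2p+(100(k+p))^{90}$. Then $\kappa\le(2k\ell)^C$ for an absolute constant $C$. Let $D$ be a $\kappa$-strong digraph with $\alpha(D)\le k$.

Apply Lemma~\ref{lem:structure} to $D$, and let $S=\bigcup_i(A_i\cup B_i)$, so that $|S|\le2t^2L\le M$. For each $i\in[\ell]$ and each ordered pair $(u,v)$ of distinct vertices of $S$, choose $d$ out-neighbors of $u$ and $d$ in-neighbors of $v$ outside $S$, and pair them up. There are at most $p$ pairs in total, and we can choose all their vertices to be distinct. By Theorem~\ref{thm:main} applied to $D-S$, the pairs can be joined by disjoint paths. Let $\cL_i$ be the system of those paths that belong to $i$.

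\begin{claim}\label{cl:robust}
Let $i\in[\ell]$, and let $\Gamma$ be a set of arcs that contains no arc of $\cL_i$ and has at most $2\ell$ arcs at each vertex. Then $D-\Gamma$ is $\kappa'$-strong and $\alpha(D-\Gamma)\le k'$.
\end{claim}

\begin{claimproof}{cl:robust}
An independent set of $D-\Gamma$ splits into at most $2\ell+1$ independent sets of $D$, so $\alpha(D-\Gamma)\le k'$.

Let $T$ be a set of fewer than $\kappa'$ vertices, and let $D'=D-\Gamma-T$. Among any $d$ out-neighbors in $D$ of a vertex of $D'$, at least one is still an out-neighbor in $D'$. In $D$, each vertex of $X$ has at least $\kappa-2M\ge d$ out-neighbors outside $X$. Each vertex outside $X$ has at least $14M/t\ge d$ out-neighbors in $Z$, and each vertex of $Z$ has at least $L/t=d$ out-neighbors in $S$. Hence every vertex of $D'$ reaches $S\setminus T$ in $D'$. By symmetry, every vertex of $D'$ is reached from $S\setminus T$.

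For distinct $u,v\in S\setminus T$, the system $\cL_i$ yields $d$ internally disjoint paths from $u$ to $v$ in $D$. Fewer than $\kappa'$ of them meet $T$. At most $4\ell$ of them have their first or last arc in $\Gamma$, and none has any other arc in $\Gamma$. So one of them lies in $D'$, and $D'$ is strongly connected.
\end{claimproof}

We choose Hamiltonian cycles $C_1,\ldots,C_\ell$ in turn, so that $C_i$ avoids the set $\Gamma_i$ of all arcs of $C_1,\ldots,C_{i-1}$ and of $\cL_{i+1},\ldots,\cL_\ell$. The earlier cycles avoid the arcs of $\cL_i$, and the systems $\cL_1,\ldots,\cL_\ell$ are vertex-disjoint. Thus $\Gamma_i$ contains no arc of $\cL_i$, and it has at most $2(i-1)+2\le2\ell$ arcs at each vertex. By Claim~\ref{cl:robust} and Theorem~\ref{thm:main}, the digraph $D-\Gamma_i$ has a Hamiltonian cycle, which we take as $C_i$.
\end{proof}

\section*{Statement on the use of AI}

The proofs and the text of this paper were produced by Claude, an AI model. They have not been refereed.

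\begin{thebibliography}{99}\small
\bibitem{BT} S. Bessy and S. Thomass\'e, Spanning a strong digraph by $\alpha$ circuits: a proof of Gallai's conjecture, \emph{Combinatorica} 27 (2007), 659--667.
\bibitem{Bondy} J. A. Bondy, A short proof of the Chen--Manalastas theorem, \emph{Discrete Math.} 146 (1995), 289--292.
\bibitem{Camion} P. Camion, Chemins et circuits hamiltoniens des graphes complets, \emph{C. R. Acad. Sci. Paris} 249 (1959), 2151--2152.
\bibitem{CM} C. C. Chen and P. Manalastas, Jr., Every finite strongly connected digraph of stability 2 has a Hamiltonian path, \emph{Discrete Math.} 44 (1983), 243--250.
\bibitem{CE} V. Chv\'atal and P. Erd\H{o}s, A note on Hamiltonian circuits, \emph{Discrete Math.} 2 (1972), 111--113.
\bibitem{CHR} M. Conforti, R. Hassin, and R. Ravi, Reconstructing edge-disjoint flow paths, \emph{Oper. Res. Lett.} 31 (2003), 273--276.
\bibitem{Edmonds} J. Edmonds, Optimum branchings, \emph{J. Res. Nat. Bur. Standards} 71B (1967), 233--240.
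\bibitem{FS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} 38 (2011), 68--99.
\bibitem{GM} T. Gallai and A. N. Milgram, Verallgemeinerung eines graphentheoretischen Satzes von R\'edei, \emph{Acta Sci. Math. (Szeged)} 21 (1960), 181--186.
\bibitem{HLNT} A. Harutyunyan, T.-N. Le, A. Newman, and S. Thomass\'e, Domination and fractional domination in digraphs, \emph{Electron. J. Combin.} 25 (2018), P3.32.
\bibitem{Jackson} B. Jackson, A Chv\'atal--Erd\H{o}s condition for Hamilton cycles in digraphs, \emph{J. Combin. Theory Ser. B} 43 (1987), 245--252.
\bibitem{JO} B. Jackson and O. Ordaz, Chv\'atal--Erd\H{o}s conditions for paths and cycles in graphs and digraphs. A survey, \emph{Discrete Math.} 84 (1990), 241--254.
\bibitem{KLOP} D. K\"uhn, J. Lapinskas, D. Osthus, and V. Patel, Proof of a conjecture of Thomassen on Hamilton cycles in highly connected tournaments, \emph{Proc. Lond. Math. Soc.} 109 (2014), 733--762.
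\bibitem{KLOS} D. K\"uhn, A. Lo, D. Osthus, and K. Staden, The robust component structure of dense regular graphs and applications, \emph{Proc. Lond. Math. Soc.} 110 (2015), 19--56.
\bibitem{KO} D. K\"uhn and D. Osthus, A survey on Hamilton cycles in directed graphs, \emph{European J. Combin.} 33 (2012), 750--766.
\bibitem{LPY} A. Lo, V. Patel, and M. A. Y{\i}ld{\i}z, Cycle partitions in dense regular digraphs and oriented graphs, arXiv:2309.11677.
\bibitem{MS} T. S. Motzkin and E. G. Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, \emph{Canad. J. Math.} 17 (1965), 533--540.
\bibitem{Pok15} A. Pokrovskiy, Highly linked tournaments, \emph{J. Combin. Theory Ser. B} 115 (2015), 339--347.
\bibitem{Pok17} A. Pokrovskiy, Edge disjoint Hamiltonian cycles in highly connected tournaments, \emph{Int. Math. Res. Not.} (2017), 429--467.
\bibitem{Pym} J. S. Pym, The linking of sets in graphs, \emph{J. London Math. Soc.} 44 (1969), 542--550.
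\bibitem{RRS} V. R\"odl, A. Ruci\'nski, and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.
\bibitem{Shan} S. Shan, Chv\'atal's toughness conjecture for dense almost regular graphs, arXiv:2611.12519.
\bibitem{Th84} C. Thomassen, Connectivity in tournaments, in \emph{Graph Theory and Combinatorics} (B. Bollob\'as, ed.), Academic Press, 1984, 305--313.
\bibitem{Th91} C. Thomassen, Highly connected non-2-linked digraphs, \emph{Combinatorica} 11 (1991), 393--395.
\end{thebibliography}

\end{document}
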